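\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\ddb}{\partial\bar{\partial}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
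\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Decomposition of $\ddb$-manifolds]
{A decomposition theorem for non-K\"ahler $\ddb$-manifolds with trivial canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a simply connected compact $\ddb$-manifold with trivial canonical bundle is locally a product of Calabi-Yau and symplectic factors, and that these factors generate all of its holomorphic forms. In dimension at most $4$ the product is global, so the Beauville--Bogomolov decomposition holds for these manifolds without a K\"ahler metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{$\ddb$-manifold} is a connected compact complex manifold on which the $\ddb$-lemma holds. Following Hashimoto--Sano \cite{HS}, we call a compact complex $n$-fold $X$ \emph{Calabi-Yau} if $\omega_X\simeq\cO_X$ and $h^{p,0}=h^{0,p}=0$ for $0<p<n$. We call $X$ \emph{irreducible symplectic} if it is simply connected and its algebra of holomorphic forms is generated by a symplectic form. Neither term includes a K\"ahler condition.

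By the Beauville--Bogomolov theorem \cite{Bo,Be}, a simply connected compact K\"ahler manifold with trivial canonical bundle is a product of manifolds of these two kinds. We show that the same two kinds of factors govern all simply connected $\ddb$-manifolds with trivial canonical bundle.

\begin{thm}\label{thm:local}
Let $X$ be a simply connected $\ddb$-manifold with $\omega_X\simeq\cO_X$. Then there is a holomorphic decomposition
\[
T_X=F_1\oplus\cdots\oplus F_k,
\]
unique up to order, with the following properties.
\begin{enumerate}
\item[(i)] Every point has a neighborhood $U_1\times\cdots\times U_k$ on which $F_i$ is the pull-back of $T_{U_i}$.
\item[(ii)] For each $i$, either $\rk F_i\ge3$ and $F_i$ carries a holomorphic volume form $\Omega_i$, or $F_i$ carries a holomorphic symplectic form $\sigma_i$, in such a way that these $k$ forms generate the algebra $\bigoplus_pH^0(X,\Omega^p_X)$.
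\end{enumerate}
In particular, the numbers $h^{p,0}(X)$ are those of a product of projective Calabi-Yau and irreducible symplectic manifolds.
\end{thm}

We call the $F_i$ the \emph{factors} of $X$. For those of rank $2$, we can pass from the local product to a global one.

\begin{thm}\label{thm:global}
Let $X$ be as in Theorem \ref{thm:local}. Assume that $\chi(\cO_X)\ne0$, that is, all factors have even rank, or that the topological Euler number $e(X)$ is non-zero. Then $X\simeq S_1\times\cdots\times S_l\times X'$, where the $S_j$ are K3 surfaces and $X'$ has no factor of rank $2$.
\end{thm}

\begin{cor}\label{cor:four}
A simply connected $\ddb$-manifold of dimension $4$ with trivial canonical bundle is a Calabi-Yau $4$-fold, an irreducible symplectic $4$-fold with $b_2\le23$, or a product of two K3 surfaces.
\end{cor}

The first step is a substitute for the holonomy group and the Bochner principle. It needs no assumption on $\pi_1(X)$.

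\begin{thm}\label{thm:bochner}
Let $X$ be an $n$-dimensional $\ddb$-manifold with $\omega_X\simeq\cO_X$. Then $X$ has a holomorphic $G$-structure, for a reductive subgroup $G\subset\SL_n(\bC)$, such that the holomorphic forms on $X$ are exactly those defined by the $G$-invariant forms on $\bC^n$. In particular, a non-zero holomorphic $p$-form has no zero, and $h^{p,0}(X)\le\binom np$.
\end{thm}

These results concern a class which is much larger than the projective one. Hashimoto--Sano \cite{HS} constructed simply connected Calabi-Yau $3$-folds with arbitrarily large $b_2$ which are not bimeromorphic to K\"ahler manifolds, and Sano \cite{Sa} obtained unbounded $b_2$ in all higher dimensions. The $\ddb$-lemma for these smoothings was studied by Chen \cite{Ch}, and it holds for the examples of Clemens and Friedman by \cite{Fr,Li}. On the projective side, a preprint of Xu \cite{Xu} bounds the Picard number in every dimension. Corollary \ref{cor:four} says that, among simply connected $\ddb$-$4$-folds with trivial canonical bundle, only the Calabi-Yau ones can have $b_2>44$.

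The closest earlier results that we know are the following. Anthes--Cattaneo--Rollenske--Tomassini \cite{ACRT} proved that the Albanese map of a manifold as in Theorem \ref{thm:bochner} is a surjective submersion, which is the last assertion for $p=1$. Biswas--Cao--Dumitrescu--Guenancia \cite{BCDG} proved the decomposition theorem for Moishezon manifolds, using singular Ricci-flat metrics on a projective model. For singular projective varieties, the decomposition of the tangent sheaf is due to Greb--Kebekus--Peternell \cite{GKP}. Our manifolds need not have any K\"ahler model.

We do not prove the global decomposition in all dimensions. It remains open for factors of rank at least $3$, and for a factor $F$ of rank $2$ with $c_2(F)=0$. In all cases it is equivalent to the existence of one compact leaf with trivial holonomy (Proposition \ref{prop:leaf}). Theorems \ref{thm:local} and \ref{thm:bochner} fail without the $\ddb$-lemma (Remark \ref{rem:sharp}).

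\subsection{Sketch of the proof}

The wedge product of holomorphic forms is a perfect pairing, as in \cite{Bo} and \cite{GKP}. Together with Luna's slice theorem, this forces the values of the holomorphic forms to lie in a single closed $\SL_n$-orbit. This gives Theorem \ref{thm:bochner}.

Cartan's classification of prolongations then plays the role of Berger's list. It splits $T_X$ into factors of type $\SL$ and $\Sp$ and a remainder $F_0$, on which the forms determine a holomorphic affine connection. When $X$ is simply connected, this connection has no local symmetry. Its invariants then define a meromorphic map to a projective manifold of dimension $\rk F_0$, and a theorem of Campana--P\u aun shows that $F_0=0$. The passage from Killing fields to meromorphic functions follows ideas of Nomizu \cite{No}, Gromov \cite{Gr1} and Dumitrescu \cite{Du}.

For Theorem \ref{thm:global}, we apply Connes' index theorem along a factor $F$ of rank $2$. The indices of $\cO_X$ and of $F$ are non-zero and have opposite signs. Hence the leaves carry either $L^2$ holomorphic functions or many $L^2$ holomorphic vector fields, and we show that non-compact leaves can do neither.

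\subsection{Notations}
We put $A^p:=H^0(X,\Omega_X^p)$ and $A:=\bigoplus_pA^p$, and write $\Omega$ for a generator of $A^n$. All foliations are holomorphic and non-singular. A \emph{local quotient} of a foliation is the space of plaques of a foliated chart. An object on $X$ is \emph{basic} if it is locally pulled back from the local quotients.

\section{Preliminaries}

On a $\ddb$-manifold we have the Hodge decomposition $H^m(X,\bC)=\bigoplus H^{p,q}$ \cite{DGMS}. Here $H^{p,q}=\overline{H^{q,p}}\simeq H^q(X,\Omega^p_X)$ consists of the classes of closed $(p,q)$-forms. In particular, holomorphic forms are closed and $A^p=H^{p,0}$.

We need two facts from invariant theory.

\begin{thm}\label{thm:git}
Let a reductive group $R$ act on an affine variety $Z$, possibly reducible.
\begin{enumerate}
\item[(i)] {\rm(\cite[III.1]{Lu})} If $\bC[Z]^R=\bC$, then $Z$ has a unique closed orbit $O$, the stabilizers of the points of $O$ are reductive, and there is an equivariant algebraic retraction $Z\to O$.
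\item[(ii)] {\rm(Rosenlicht, see \cite{PV})} If $Z$ is irreducible, then $\bC(Z)^R$ has transcendence degree at least $\dim Z-\dim R$.
\end{enumerate}
\end{thm}

The \emph{first prolongation} $\fg^{(1)}$ of a complex Lie algebra $\fg\subset\mathfrak{gl}(V)$ is the space of symmetric bilinear maps $S\colon V\times V\to V$ such that $S(u,\cdot)\in\fg$ for all $u$. Cartan's classification contains the following statement.

\begin{thm}[cf.\ \cite{KN}]\label{thm:cartan}
If $\fg\subset\fsl(V)$ acts irreducibly and $\fg^{(1)}\ne0$, then $\fg=\fsl(V)$, or $\fg=\fsp(V)$ for a symplectic form on $V$.
\end{thm}

\begin{cor}\label{cor:prolong}
Let $\fg$ be the Lie algebra of a reductive subgroup of $\SL(V)$. Then there are a $\fg$-stable decomposition $V=V_0\oplus V_1\oplus\cdots\oplus V_k$ and ideals $\fg_1,\dots,\fg_k\subset\fg$ such that $\fg_i$ is $\fsl(V_i)$ or $\fsp(V_i)$, $\fg_iV_j=0$ for $j\neq i$, and $\fg^{(1)}=\bigoplus_{i\ge1}\fg_i^{(1)}$. Here $\dim V_i\ge2$ for $i\ge1$.
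\end{cor}

\begin{proof}
Write $V=\bigoplus U_a$ with $U_a$ irreducible. Let $\fh_a\subset\fsl(U_a)$ be the ideal of $\fg$ which annihilates all $U_b$ with $b\ne a$. For $S\in\fg^{(1)}$ and $a\ne b$, we have $S(U_a,U_b)\subset U_a\cap U_b=0$. Hence $\fg^{(1)}=\bigoplus\fh_a^{(1)}$.

Since $\fg$ is the product of $\fh_a$ and another ideal, $U_a$ is a sum of copies of one irreducible $\fh_a$-module. An element of $\fh_a$ which annihilates one copy is zero. If there are at least two copies, the above argument applied to $\fh_a$ therefore gives $\fh_a^{(1)}=0$. Thus Theorem \ref{thm:cartan} applies whenever $\fh_a^{(1)}\neq0$. We take the corresponding $U_a$ as $V_1,\dots,V_k$, and the sum of the others as $V_0$.
\end{proof}

\begin{lem}\label{lem:connection}
Let $Q$ be a holomorphic $G$-structure on a complex manifold, with $G\subset\GL(V)$ reductive. Let $N\subset G$ be a closed normal subgroup with $\fg^{(1)}\subset V^*\otimes\operatorname{Lie}N$. Then $Q/N$ has a holomorphic connection. It can be chosen compatibly with all local isomorphisms of $G$-structures.
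\end{lem}

\begin{proof}
The antisymmetrization $V^*\otimes\fg\to\Lambda^2V^*\otimes V$ has kernel $\fg^{(1)}$. Fix a $G$-stable complement $C$ of its image. Locally, $Q$ has holomorphic connections whose torsion takes values in $C$. Two of them differ by a tensor with values in $\fg^{(1)}$, so they induce the same connection on $Q/N$.
\end{proof}

\begin{thm}[\cite{CP}]\label{thm:CP}
Let $B$ be a smooth projective variety with $K_B$ pseudo-effective. Then every torsion-free quotient of $(\Omega^1_B)^{\otimes m}$ has pseudo-effective determinant.
\end{thm}

Finally, let $F$ be a foliation on a compact Hermitian manifold $X$, with a smooth positive basic volume form $\eta$ on its normal bundle. Almost every leaf has trivial holonomy, since a holomorphic map other than the identity has a fixed locus of measure zero. The leaves are complete for the induced metric, and their volume form and $\eta$ define a measure on $X$. For a Hermitian holomorphic bundle $E$, put
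\[
h^q_\eta(E):=\int_X\sum_j|s_j(x)|^2,
\]
where $(s_j)$ is an orthonormal basis of the $E$-valued $L^2$ harmonic $(0,q)$-forms on the leaf $L_x$ through $x$.

\begin{thm}[Connes \cite{Co}, see also \cite{MS}]\label{thm:connes}
The numbers $h^q_\eta(E)$ are finite, and
\[
\sum_q(-1)^qh^q_\eta(E)=\int_X\ch(E)\td(F)\wedge\eta .
\]
\end{thm}

\section{Decomposition of the tangent bundle}

\subsection{The Bochner principle}

Let $X$ be an $n$-dimensional $\ddb$-manifold with $\omega_X\simeq\cO_X$.

\begin{lem}\label{lem:duality}
The pairing $A^p\times A^{n-p}\to A^n=\bC\Omega$ is perfect.
\end{lem}

\begin{proof}
We have $H^{n,n-p}=\Omega\cdot H^{0,n-p}$ since $\omega_X$ is trivial. By conjugation, $H^{n-p,n}=A^{n-p}\cdot\bar\Omega$. Poincar\'e duality pairs this space perfectly with $A^p$. Hence, for $0\ne\alpha\in A^p$, there is $\beta\in A^{n-p}$ with $\int\alpha\wedge\beta\wedge\bar\Omega\ne0$. This holds for every $p$.
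\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bochner}]
Let $V=\bC^n$. Let $P\to X$ be the principal $\SL(V)$-bundle of frames in which $\Omega$ is the standard volume form. Choose a basis $\alpha_1,\dots,\alpha_N$ of $A$ with $\alpha_j\in A^{p_j}$. It defines an equivariant holomorphic map
\[
a\colon P\to W:=\bigoplus_j\Lambda^{p_j}V^* .
\]
An invariant polynomial on $W$ gives a holomorphic function on $X$, which is constant. Hence $a(P)$ lies in one fiber $Z$ of $W\to W/\!/\SL(V)$. Let $\rho\colon Z\to O$ be a retraction onto the closed orbit, as in Theorem \ref{thm:git}(i).

\begin{claim}
We have $a(P)=O$.
\end{claim}

\begin{proof}[Proof of Claim]
The components of the equivariant map $\rho\circ a$ are again holomorphic forms on $X$. Hence there is a constant matrix $M=(M_{jl})$, with $M_{jl}=0$ unless $p_j=p_l$, such that
\[
\rho(w)_j=\sum_lM_{jl}w_l
\]
for all $w\in a(P)$. This identity also holds on the Zariski closure of $a(P)$, which is $\SL(V)$-stable and so contains $O$. Thus $w_j=\sum_lM_{jl}w_l$ for $w\in O$.

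The top degree parts of the products $w_j\wedge w_l$ are invariant polynomials, so they are constant on $Z$. They form an invertible matrix by Lemma \ref{lem:duality}. Hence $w_1,\dots,w_N$ are linearly independent for every $w\in Z$. It follows that $M$ is the identity, and $a=\rho\circ a$.
\end{proof}

Fix $w\in O$ and let $G$ be its stabilizer, which is reductive. Then $Q:=a^{-1}(w)$ is a holomorphic $G$-structure in whose frames all the $\alpha_j$ are constant. Conversely, every element of $(\Lambda V^*)^G$ defines a holomorphic form on $X$. Thus $A=(\Lambda V^*)^G$.
\end{proof}

Note that $G$ is the pointwise stabilizer of $A\subset\Lambda V^*$ in $\GL(V)$.

\subsection{On transverse affine connections}

The next proposition does not use the $\ddb$-lemma.

\begin{prop}\label{prop:rigid}
Let $X$ be a simply connected compact complex manifold with $H^0(X,T_X)=0$, and let $T_X=F\oplus F'$ with $F'$ integrable. Assume that each local quotient of $F'$ carries a holomorphic volume form and a holomorphic affine connection preserving it, and that the transition maps respect both. Then $F=0$.
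\end{prop}

\begin{proof}
Suppose that $r:=\rk F>0$. Let $\Omega_F\in H^0(X,\Lambda^rF^*)$ be the given basic volume form. Let $P\to X$ be the $\SL_r$-bundle of unimodular frames of $F$, and put $d:=r+\dim\SL_r$. Note that $P$ is simply connected. Locally, $P$ is the pull-back of the unimodular frame bundle $P_U$ of a local quotient $U$.

The standard horizontal fields of the connection and the fundamental fields of $\SL_r$ give a holomorphic frame $e_1,\dots,e_d$ of $T_{P_U}$. Write $[e_i,e_j]=\sum c_{ij}^le_l$. Let $R_s$ be the span of the $c^l_{ij}$ and their iterated derivatives along the $e_i$ of order at most $s$, and put $R:=\bigcup R_s$. These functions glue to functions on $P$. Since $\SL_r$ preserves the span of the $e_i$, each $R_s$ is a finite-dimensional $\SL_r$-module.

\begin{claim}\label{claim:killing}
The differentials of the elements of $R$ span the cotangent bundle of $P_U$.
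\end{claim}

\begin{proof}[Proof of Claim]
Let $\cK_p\subset T_pP_U$ be their common kernel, and let $\varphi_t$ be the local flow of some $e_i$. For $\xi\in\cK_p$ and $f\in R$, all derivatives of the holomorphic function $t\mapsto\xi(f\circ\varphi_t)$ vanish at $0$. Hence $d\varphi_t(\cK_p)=\cK_{\varphi_t(p)}$. These flows are locally transitive, so $\cK$ is a holomorphic subbundle.

The rule $D_{e_i}\xi:=[e_i,\xi]$ defines a holomorphic connection on $\cK$. Its curvature is
\[
[[e_i,e_j],\xi]-\sum_lc^l_{ij}[e_l,\xi]=-\sum_l\xi(c^l_{ij})\,e_l=0 .
\]
The pull-backs of $(\cK,D)$ glue to a flat bundle on $P$, which is spanned by its global parallel sections.

Such a section $\xi$ is locally a vector field on $P_U$ which commutes with all the $e_i$. It is therefore $\SL_r$-invariant and projects to a global section of $F\subset T_X$. This section is zero, so $\xi$ is vertical. Regard $\xi$ as a function with values in $\fsl_r$. The horizontal part of its bracket with the horizontal field of $v\in\bC^r$ is $\pm\xi v$. Hence $\xi=0$, and $\cK=0$.
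\end{proof}

Fix a large $s$, and let $Z$ be the Zariski closure of the image of the evaluation map $P\to R_s^*$. It is irreducible, and $\dim Z\ge d$ by Claim \ref{claim:killing}. By Theorem \ref{thm:git}(ii), the field $\bC(Z)^{\SL_r}$ has transcendence degree at least $r$. It embeds in the field $\cM$ of basic meromorphic functions on $X$. Since $X$ is compact, $\cM$ is finitely generated, and algebraically independent elements have generically independent differentials. Hence $\cM$ has transcendence degree exactly $r$.

We obtain a smooth projective variety $B$ of dimension $r$ with $\bC(B)=\cM$, a modification $\mu\colon\tilde X\to X$ with $\tilde X$ smooth, and a surjection $g\colon\tilde X\to B$. By Hironaka's flattening theorem \cite{Hi}, we may assume that every prime divisor of $\tilde X$ whose image in $B$ has codimension at least $2$ is $\mu$-exceptional. Let $E\subset B$ be the sum of the finitely many prime divisors $D$ such that $g^*D$ is $\mu$-exceptional.

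Let $t$ be a basic holomorphic section of $(F^*)^{\otimes m}$. If we express $t$ by the differentials of a transcendence basis of $\cM$, then its coefficients lie in $\cM$. Thus $t$ is the pull-back of a rational section $t_B$ of $(\Omega^1_B)^{\otimes m}$. In the same way, $\Omega_F$ comes from a rational $r$-form $\Omega_B$.

\begin{claim}\label{claim:poles}
The divisor $K_B=\dv\Omega_B$ is effective and supported on $E$. Every $t_B$ is regular outside $E$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $D\subset B$ be a prime divisor, and let $\tilde D$ be a component of $g^*D$ which dominates $D$, of multiplicity $e$. The form $g^*\Omega_B=\mu^*\Omega_F$ has order $e(\ord_D\Omega_B+1)-1$ along $\tilde D$. It is holomorphic, so $\ord_D\Omega_B\ge0$.

If $D\not\subset E$, then we can take $\tilde D$ not $\mu$-exceptional, by our choice of $g$. The above order is then $0$, so $e=1$ and $\ord_D\Omega_B=0$. Thus $g$ is a submersion at a general point of $\tilde D$. Since $g^*t_B$ is holomorphic, $t_B$ is regular along $D$.
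\end{proof}

Now take a non-constant $\phi\in\bC(Z)^{\SL_r}$. The ideal $\{b\in\bC[Z]\mid\phi b\in\bC[Z]\}$ is non-zero and $\SL_r$-stable, so it contains an irreducible submodule $I$. The inclusion of $I$ and the multiplication by $\phi$ define two equivariant morphisms $Z\to I^*$. Embed $I^*$ in a tensor power of $(\bC^r)^*$. In this way we obtain a basic holomorphic section $t\ne0$ of some $(F^*)^{\otimes m}$ such that $\phi t$ is also holomorphic.

Let $\cL\subset(\Omega^1_B)^{\otimes m}$ be the saturated subsheaf of rank one of which $t_B$ is a rational section. Let $\Delta$ be the polar divisor of $\phi$ on $B$. Claim \ref{claim:poles}, applied to $t$ and $\phi t$, shows that $\dv t_B\ge\Delta-cE$ for some $c$. By Theorem \ref{thm:CP}, the class $mr^{m-1}K_B-\cL$ is pseudo-effective. Hence so is $c'E-\Delta$ for some $c'$.

Let $\gamma$ be a Gauduchon metric on $X$, that is, a Hermitian form with $\ddb\gamma^{n-1}=0$, where $n=\dim X$. For a divisor $M$ on $B$, put
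\[
\deg M:=\int_{g^*M}\mu^*\gamma^{n-1}.
\]
This depends only on the linear equivalence class of $M$, and is non-negative if $M$ is effective. We have $\deg E=0$. We also have $\deg\Delta>0$, since $\phi$ has a pole on $X$. For $H$ ample and all $l>0$, the divisor $l(c'E-\Delta)+H$ is big, so $\deg H\ge l\deg\Delta$. This is a contradiction.
\end{proof}

\subsection{The local product structure}

\begin{proof}[Proof of Theorem \ref{thm:local}]
A closed holomorphic $1$-form on $X$ is exact, so $A^1=0$. By Lemma \ref{lem:duality}, we obtain $H^0(X,T_X)\simeq A^{n-1}=0$.

Let $Q$ be the $G$-structure of Theorem \ref{thm:bochner}, and decompose $V=V_0\oplus\cdots\oplus V_k$ as in Corollary \ref{cor:prolong}. Let $G^\circ$ be the identity component of $G$, and put $H:=[G^\circ,G^\circ]$.

\begin{claim}\label{claim:ss}
$Q$ reduces to a holomorphic $H$-structure, and $A=(\Lambda V^*)^H$.
\end{claim}

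\begin{proof}[Proof of Claim]
The finite covering $Q/G^\circ\to X$ is trivial, so $Q$ reduces to a $G^\circ$-structure $Q^\circ$. The simple ideals $\fg_i$ lie in $\operatorname{Lie}H$. By Lemma \ref{lem:connection}, the principal bundle $Q^\circ/H$ with group $G^\circ/H\simeq(\bC^*)^l$ has a holomorphic connection. The components of its curvature are holomorphic $2$-forms. They represent multiples of first Chern classes, which lie in $H^{1,1}$, so they vanish. Thus $Q^\circ/H$ is flat, hence trivial, and a section gives the reduction. It follows that $(\Lambda V^*)^H\subset A=(\Lambda V^*)^G$.
\end{proof}

Write $\operatorname{Lie}H=\fh_0\oplus\fg_1\oplus\cdots\oplus\fg_k$. The ideal $\fh_0$ is semisimple and commutes with $\fg_i$, so it acts trivially on $V_i$ for $i\ge1$ by Schur's lemma. Hence we have a decomposition $T_X=F_0\oplus\cdots\oplus F_k$, and
\[
A=A_0\otimes A_1\otimes\cdots\otimes A_k,\qquad A_0=(\Lambda V_0^*)^{\fh_0},\quad A_i=(\Lambda V_i^*)^{\fg_i}.
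\]
For $i\ge1$, the algebra $A_i$ is generated by a volume form or by a symplectic form on $V_i$.

For every $j\ge0$, the algebra $A_j$ contains a volume form on $F_j$. This form is closed, so its kernel $F'_j:=\bigoplus_{l\ne j}F_l$ is integrable. The maps to the local quotients of the $F'_j$ give the local product structure. All forms in $A_j$ are closed and annihilate $F'_j$, so they are basic.

It remains to show that $F_0=0$. The group $G$ fixes the volume forms, so it preserves every $V_j$. Since $G$ is the pointwise stabilizer of $A$, we have $G=G_0\times\cdots\times G_k$, where $G_j\subset\SL(V_j)$ is the pointwise stabilizer of $A_j$. Thus $G_0$ is reductive, and the first prolongation of its Lie algebra is zero by Corollary \ref{cor:prolong}. The basic forms in $A_0$ define $G_0$-structures on the local quotients of $F'_0$, and the transition maps preserve them. Lemma \ref{lem:connection} with $N=\{1\}$ gives connections as in Proposition \ref{prop:rigid}. Hence $F_0=0$.

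For any decomposition as in the theorem, the stabilizer of $A$ at a point $x$ is the product of the groups $\SL(F_{i,x})$ or $\Sp(F_{i,x})$. The $F_{i,x}$ are its only irreducible subspaces in $T_xX$, which proves the uniqueness.
\end{proof}

\section{Global splitting}

In this section, $X$ is as in Theorem \ref{thm:local}, $F$ is one of its factors, and $F'$ is the sum of the others. We write $\Omega_F,\Omega_{F'}\in A$ for their volume forms.

\subsection{Compact leaves}

The first part of the following proof is the usual argument for global stability (cf.\ \cite{Pe}), with $\Omega_F\wedge\bar\Omega_F$ in place of a power of a K\"ahler form.

\begin{prop}\label{prop:leaf}
If $F$ has a compact leaf $L$ with trivial holonomy, then $X\simeq L\times X'$, and $F$ and $F'$ are the pull-backs of $T_L$ and $T_{X'}$.
\end{prop}

\begin{proof}
By Reeb's stability theorem, the compact leaves with trivial holonomy fill an open set. Let $U$ be a connected component of this set. Since $\Omega_F\wedge\bar\Omega_F$ is closed, all leaves in $U$ have the same volume for this form. Fix a finite cover of $X$ by relatively compact product charts. Then there is $N$ such that a leaf in $U$ has at most $N$ plaques in each chart.

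A leaf $L_0$ in the closure $\bar U$ satisfies the same bound, since distinct plaques persist in nearby leaves. Hence $L_0$ is compact. Let $h$ be an element of its holonomy group. Near the base point, $h^{N!}$ fixes the points of $U$ in the transversal, so it is the identity by analytic continuation. A germ of finite order with trivial linear part is trivial. Thus the holonomy group is linear and of finite exponent, so it is finite by Burnside's theorem.

By Reeb's theorem again, $L_0$ has a neighborhood filled by compact leaves with finite holonomy. Those with trivial holonomy form the complement of a proper analytic subset, so they all lie in $U$. Hence $\bar U$ is open, and $\bar U=X$.

The leaf space $X':=X/F$ is therefore a compact complex orbifold. Its orbifold fundamental group is a quotient of $\pi_1(X)$, so it is trivial. Pull back a metric on $X'$ to the bundle $F'$. Each leaf of $F'$ is then complete and maps to $X'$ by a local isometry of orbifolds. This map is an orbifold covering, hence an isomorphism. Thus $X'$ is smooth and the leaves of $F'$ are sections of $X\to X'$, which gives the product.
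\end{proof}

\subsection{Factors of rank $2$}

Assume now that $\rk F=2$, and write $\sigma=\Omega_F$. Fix a Hermitian form $\gamma$ on $X$ for which $\sigma|_F$ has constant norm. On the leaves of $F$, the compactness of $X$ gives the following two properties.
\begin{enumerate}
\item[(a)] An $L^2$ holomorphic function or vector field tends to zero at infinity, together with its first derivatives. This follows from Cauchy's estimates on plaques.
\item[(b)] There is $\delta>0$ such that every closed complex curve through a point $x$ has area at least $\delta$ in the unit ball $B(x)$ of the leaf. This is Lelong's inequality.
\end{enumerate}
On a non-compact leaf, a holomorphic function which tends to zero at infinity vanishes by the maximum principle. In particular, such a leaf has no non-zero $L^2$ holomorphic function.

\begin{lem}\label{lem:fields}
On a non-compact leaf $L$ of $F$, the space of $L^2$ holomorphic vector fields has dimension at most $1$.
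\end{lem}

\begin{proof}
Suppose that $v,v'$ are linearly independent, and put $\theta:=\sigma(v,\cdot)$ and $\theta':=\sigma(v',\cdot)$. The functions $\sigma(v,v')$, $d\theta/\sigma$ and $d\theta'/\sigma$ vanish by (a). Hence $\theta'=f\theta$ for a non-constant meromorphic function $f$, and $df\wedge\theta=0$. Since $v$ is bounded, it generates a holomorphic action of $\bC$ on $L$, and this action preserves $f$.

The function $f$ has no point of indeterminacy. Indeed, near such a point $x$, write $\theta=dh$ with $h(x)=0$. Then $h$ would vanish on the branches through $x$ of all general levels of $f$, so $h=0$. Thus $f\colon L\to\bP^1$ is holomorphic.

Let $\Sigma\subsetneq L$ be the analytic set where $v=0$ or $f$ is critical. Where $f$ is finite and submersive, we have $\theta=\lambda\,df$, and $\lambda$ is locally a function of $f$. Hence $f$ is constant on every irreducible curve along which $\theta$ vanishes. It follows that $f(\Sigma)$ has measure zero.

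Let $U\subset L\setminus\Sigma$ be the set of points $x$ whose stabilizer $\Lambda_x\subset\bC$ is a lattice of rank $2$.

\begin{claim}
$U$ is open and non-empty, and $\Lambda_x$ depends holomorphically on $x\in U$.
\end{claim}

\begin{proof}[Proof of Claim]
As in \cite{Gr2}, we use Fubini's theorem:
\[
\int_{\bC}\Big(\int_{f^{-1}(c)}|\lambda|^2\gamma\Big)\sqrt{-1}\,dc\wedge d\bar c=\int_L\sqrt{-1}\,\theta\wedge\bar\theta\wedge\gamma<\infty .
\]
The inner integral is finite for some $c\in f(L)\setminus f(\Sigma)$. On a connected component of $f^{-1}(c)$, the function $\lambda$ is a non-zero constant. This component has finite area, so it is compact by (b). Since $v$ is tangent to it and has no zero on it, it is a compact orbit.

Near any compact orbit in $L\setminus\Sigma$, the map $f$ is a proper submersion and $v$ has no zero. The nearby fibers are therefore compact orbits, and their periods vary holomorphically.
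\end{proof}

For a lattice $\Lambda$, let $a(\Lambda)$ be its covolume, and let $\Delta(\Lambda)=g_2^3-27g_3^2\ne0$ be its discriminant. The function $a^6|\Delta|$ is invariant under scaling. It is bounded and tends to zero at the cusp of the moduli space. Define
\[
\Phi(x):=\Delta(\Lambda_x)\ \text{ for }x\in U,\qquad \Phi(x):=0\ \text{ for }x\in L\setminus(\Sigma\cup U).
\]
Up to a fixed constant, $a(\Lambda_x)$ is the integral of $|v|^{-2}\gamma$ over the orbit of $x$. By (b), there are $c_1,c_2>0$ such that, for $x\in U$,
\begin{equation}\label{eq:decay}
a(\Lambda_x)\ge c_1\Big(\sup_{B(x)}|v|\Big)^{-2},\qquad |\Phi(x)|\le c_2\sup_{B(x)}|v|^{12}.
\end{equation}

We check that $\Phi$ is continuous on $L\setminus\Sigma$. Let $x_j\to x\notin\Sigma$ with $|\Phi(x_j)|\ge\epsilon>0$. The covolumes $a(\Lambda_{x_j})$ are bounded above since $a^6|\Delta|$ is bounded, and away from zero by \eqref{eq:decay}. Hence $a^6|\Delta|$ is also bounded away from zero on this sequence, and a subsequence of the $\Lambda_{x_j}$ converges to a lattice. This lattice fixes $x$. The stabilizer of $x$ is discrete because $v(x)\ne0$, so $x\in U$.

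By Rad\'o's theorem, $\Phi$ is holomorphic on $L\setminus\Sigma$. By \eqref{eq:decay} and (a), it extends holomorphically to $L$ and tends to zero at infinity. Hence $\Phi=0$, which contradicts $U\ne\emptyset$.
\end{proof}

\begin{prop}\label{prop:K3}
If $c_2(F)\ne0$ in $H^4(X,\bC)$, then $F$ has a compact leaf with trivial holonomy.
\end{prop}

\begin{proof}
Let $\eta$ be the positive basic volume form $(\sqrt{-1})^{(n-2)^2}\Omega_{F'}\wedge\bar\Omega_{F'}$, and put $\nu:=\int_Xc_2(F)\wedge\eta$.

\begin{claim}\label{claim:nu}
We have $\nu\ne0$.
\end{claim}

\begin{proof}[Proof of Claim]
The bundle $F$ is the normal bundle of the foliation $F'$. It has a Bott connection, whose curvature lies in the ideal generated by $F^*$ \cite{Bott}. Hence $c_2(F)$ is represented by a closed form $\sigma\wedge\beta$. The form $\beta^{0,2}$ is $\bar\partial$-closed, so its Dolbeault class is that of $\bar\tau$ for some $\tau\in A^2$. Since $c_2(F)\in H^{2,2}$, we obtain $c_2(F)=[\sigma\wedge\bar\tau]$.

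We have $\sigma\cdot c_2(F)=0$, and $c_2(F)$ is real, so $[\sigma\wedge\bar\sigma\wedge\bar\tau]=0$. If $\sigma\wedge\tau$ were non-zero, this class would divide $[\Omega\wedge\bar\Omega]\ne0$ by Lemma \ref{lem:duality}. Hence $\sigma\wedge\tau=0$, and $\tau\in\bC\sigma$ by Theorem \ref{thm:local}. Thus $c_2(F)$ is a non-zero multiple of $[\sigma\wedge\bar\sigma]$.
\end{proof}

We have $\td(F)=1+c_2(F)/12+\cdots$ and $\ch(F)=2-c_2(F)+\cdots$. The canonical bundle of the leaves is trivial and $F\simeq F^*$, so the Hodge star operator gives $h^2_\eta=h^0_\eta$ for both $\cO_X$ and $F$. Theorem \ref{thm:connes} reads
\begin{equation}\label{eq:index}
2h^0_\eta(\cO_X)-h^1_\eta(\cO_X)=\frac{\nu}{12},\qquad 2h^0_\eta(F)-h^1_\eta(F)=-\frac{5\nu}{6}.
\end{equation}

Suppose that no leaf with trivial holonomy is compact. Then almost all leaves are non-compact and have infinite volume. In particular, $h^0_\eta(\cO_X)=0$.

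Let $\kappa(x)=\sum_j|s_j(x)|^2$ be the integrand which defines $h^0_\eta(F)$. By Lemma \ref{lem:fields}, its integral over almost every leaf is at most $1$. Since $\eta$ is invariant under holonomy, we may exchange the two integrations in
\[
\vol(X)\ge\int_X\Big(\int_{L_x}\kappa(y)\,dy\Big)dx=\int_X\kappa(y)\vol(L_y)\,dy .
\]
Hence $\kappa=0$ almost everywhere, and $h^0_\eta(F)=0$. Now \eqref{eq:index} gives both $\nu\le0$ and $\nu\ge0$. This contradicts Claim \ref{claim:nu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $F$ be a factor of rank $2$, and suppose that $c_2(F)=0$. Then $e(X)=c_2(F)\,c_{n-2}(F')=0$. Moreover, $\chi(\cO_X)=\int\td_n(F')=0$ by Bott's vanishing theorem \cite{Bott}, since $F'$ is the normal bundle of a foliation of codimension $n-2$. This contradicts the assumption.

Hence $X\simeq S\times X'$ by Propositions \ref{prop:K3} and \ref{prop:leaf}. Both $S$ and $X'$ are simply connected and have trivial canonical bundle, so $S$ is a K3 surface. As a holomorphic retract of $X$, the manifold $X'$ satisfies the $\ddb$-lemma. Since $\chi(\cO_X)=2\chi(\cO_{X'})$ and $e(X)=24e(X')$, we conclude by induction.
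\end{proof}

\subsection{On $4$-folds}

In dimensions $2$ and $3$ there is only one factor, so $X$ is a K3 surface or a Calabi-Yau $3$-fold.

\begin{proof}[Proof of Corollary \ref{cor:four}]
If $X$ has two factors, then both have rank $2$ and $\chi(\cO_X)=4$. By Theorem \ref{thm:global}, $X$ is a product of K3 surfaces. Otherwise, $X$ is Calabi-Yau or irreducible symplectic. In the last case, Guan's proof \cite{Gu} of $b_2\le23$ needs no K\"ahler metric, as we now check. We may assume that $b_2\ge3$.

Normalize the symplectic form by $\int\sigma^2\bar\sigma^2=1$. For $x=s\sigma+\alpha+t\bar\sigma$ with $\alpha\in H^{1,1}$, put $q(x):=st+\int\alpha^2\sigma\bar\sigma$. The map $\sigma\colon H^{1,j}\to H^{3,j}$ is bijective for all $j$, and so is its conjugate. Hence $q$ is non-degenerate.

The Kuranishi space of $X$ is smooth \cite[Theorem 3.3]{ACRT}, and the differential of the period map is the isomorphism $H^1(X,T_X)\simeq H^{1,1}$. Thus the holomorphic $2$-forms on the small deformations of $X$ fill a germ of a hypersurface in $H^2(X,\bC)$ at $\sigma$, on which $x^3=0$. Since $\int x^3\bar\sigma=3s\,q(x)$, this germ is open in the irreducible quadric $\{q=0\}$.

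Therefore the quartic form $\int x^4$ and its differential vanish on the quadric, and $\int x^4=6q(x)^2$. The bilinear form on $\Sym^2H^2$ obtained by polarizing $q^2$ is non-degenerate. Hence $\Sym^2H^2\to H^4$ is injective.

The Riemann--Roch theorem with $c_1=0$ gives $\chi(\Omega^2_X)=22\chi(\cO_X)-4\chi(\Omega^1_X)$. By $\chi(\cO_X)=3$ and $h^{3,1}=h^{1,1}$, this is Salamon's relation $b_4=46+10b_2-b_3$ \cite{Sal}. Thus $b_2(b_2+1)/2\le46+10b_2$, that is, $b_2\le23$.
\end{proof}

\begin{rem}
Theorem \ref{thm:global} also gives the complete decomposition into Calabi-Yau and irreducible symplectic manifolds in dimension $5$ when $e(X)\ne0$, and in dimension $6$ when $\chi(\cO_X)\ne0$. Indeed, at most one factor has rank greater than $2$ in these cases.
\end{rem}

\begin{rem}\label{rem:sharp}
The $\ddb$-lemma cannot be dropped, as the following variant of Fei's construction \cite{Fe} shows. Let $Z\to\bP^1$ be the twistor family of a K3 surface $S$, so that $\omega_{Z/\bP^1}$ is the pull-back of $\cO(-2)$. Let $Y\to\bP^1$ be a smooth Weierstrass elliptic surface whose canonical bundle is the pull-back of $\cO(2d)$, where $d\ge1$. Compose its projection with a map $\bP^1\to\bP^1$ of degree $d$, and put $X:=Y\times_{\bP^1}Z$. Then $\omega_X\simeq\cO_X$, and $X$ is diffeomorphic to the simply connected projective manifold $Y\times S$. However, $h^{2,0}(X)\ge2d+1$, and the $2$-forms coming from $Y$ vanish along divisors.

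Simple connectedness is also needed, even if tori and finite covers are allowed as in the K\"ahler case. There are solvmanifolds with trivial canonical bundle which satisfy the $\ddb$-lemma and are not covered by tori \cite{AK}.
\end{rem}

\begin{thebibliography}{BCDG}

\bibitem[ACRT]{ACRT} B. Anthes, A. Cattaneo, S. Rollenske and A. Tomassini, \emph{$\ddb$-complex symplectic and Calabi--Yau manifolds: Albanese map, deformations and period maps}, Ann. Global Anal. Geom. \textbf{54} (2018).

\bibitem[AK]{AK} D. Angella and H. Kasuya, \emph{Bott--Chern cohomology of solvmanifolds}, Ann. Global Anal. Geom. \textbf{52} (2017).

\bibitem[BCDG]{BCDG} I. Biswas, J. Cao, S. Dumitrescu and H. Guenancia, \emph{Geometry of $K$-trivial Moishezon manifolds: decomposition theorem and holomorphic geometric structures}, Math. Ann. (2025).

\bibitem[Be]{Be} A. Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983).

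\bibitem[Bog]{Bo} F. Bogomolov, \emph{K\"ahler manifolds with trivial canonical class}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{38} (1974); \emph{The decomposition of K\"ahler manifolds with a trivial canonical class}, Mat. Sb. \textbf{93} (1974).

\bibitem[Bot]{Bott} R. Bott, \emph{On a topological obstruction to integrability}, Proc. Sympos. Pure Math. \textbf{16} (1970).

\bibitem[Ch]{Ch} K.-W. Chen, \emph{On the Hodge structures of global smoothings of normal crossing varieties}, preprint (2024).

\bibitem[Co]{Co} A. Connes, \emph{Sur la th\'eorie non commutative de l'int\'egration}, Lecture Notes in Math. \textbf{725}, Springer, 1979.

\bibitem[CP]{CP} F. Campana and M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019).

\bibitem[DGMS]{DGMS} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. \textbf{29} (1975).

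\bibitem[Du]{Du} S. Dumitrescu, \emph{Structures g\'eom\'etriques holomorphes sur les vari\'et\'es complexes compactes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001).

\bibitem[Fe]{Fe} T. Fei, \emph{A construction of non-K\"ahler Calabi--Yau manifolds and new solutions to the Strominger system}, Adv. Math. \textbf{302} (2016).

\bibitem[Fr]{Fr} R. Friedman, \emph{The $\ddb$-lemma for general Clemens manifolds}, Pure Appl. Math. Q. \textbf{15} (2019).

\bibitem[GKP]{GKP} D. Greb, S. Kebekus and T. Peternell, \emph{Singular spaces with trivial canonical class}, Adv. Stud. Pure Math. \textbf{70} (2016).

\bibitem[Gr1]{Gr1} M. Gromov, \emph{Rigid transformations groups}, G\'eom\'etrie diff\'erentielle, Travaux en Cours \textbf{33}, Hermann, 1988.

\bibitem[Gr2]{Gr2} M. Gromov, \emph{Sur le groupe fondamental d'une vari\'et\'e k\"ahl\'erienne}, C. R. Acad. Sci. Paris \textbf{308} (1989).

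\bibitem[Gu]{Gu} D. Guan, \emph{On the Betti numbers of irreducible compact hyperk\"ahler manifolds of complex dimension four}, Math. Res. Lett. \textbf{8} (2001).

\bibitem[Hi]{Hi} H. Hironaka, \emph{Flattening theorem in complex-analytic geometry}, Amer. J. Math. \textbf{97} (1975).

\bibitem[HS]{HS} K. Hashimoto and T. Sano, \emph{Examples of non-K\"ahler Calabi-Yau $3$-folds with arbitrarily large $b_2$}, arXiv:1902.01027.

\bibitem[KN]{KN} S. Kobayashi and T. Nagano, \emph{On filtered Lie algebras and geometric structures} I--III, J. Math. Mech. \textbf{13} (1964), \textbf{14} (1965).

\bibitem[Li]{Li} C. Li, \emph{Polarized Hodge structures for Clemens manifolds}, arXiv:2202.10353.

\bibitem[Lu]{Lu} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France \textbf{33} (1973).

\bibitem[MS]{MS} C. Moore and C. Schochet, \emph{Global analysis on foliated spaces}, 2nd ed., Cambridge Univ. Press, 2006.

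\bibitem[No]{No} K. Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. \textbf{72} (1960).

\bibitem[Pe]{Pe} J. V. Pereira, \emph{Global stability for holomorphic foliations on Kaehler manifolds}, Qual. Theory Dyn. Syst. \textbf{2} (2001).

\bibitem[PV]{PV} V. Popov and E. Vinberg, \emph{Invariant theory}, Encyclopaedia Math. Sci. \textbf{55}, Springer, 1994.

\bibitem[Sal]{Sal} S. Salamon, \emph{On the cohomology of K\"ahler and hyper-K\"ahler manifolds}, Topology \textbf{35} (1996).

\bibitem[San]{Sa} T. Sano, \emph{Examples of non-K\"ahler Calabi-Yau manifolds with arbitrarily large $b_2$}, arXiv:2102.13437.

\bibitem[Xu]{Xu} K. Xu, \emph{Picard ranks and Hodge numbers of Calabi-Yau varieties}, arXiv:2611.30618.

\end{thebibliography}

\end{document}
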